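# The Sharp Rate of Convergence of Weakly Driven Exclusion Processes to the KPZ Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a strong approximation theorem of Komlós–Major–Tusnády type for the KPZ equation. Take the symmetric simple exclusion process on a ring and perturb its jump rates by an arbitrary local function of size $n^{-1/2}$ with non-zero flux curvature. We couple the rescaled height function with a solution of the KPZ equation so that their uniform distance is at most $n^{-1/2+\kappa}$, for any $\kappa>0$. The exponent $1/2$ is optimal. No integrability, gradient condition or knowledge of the invariant measure is needed, and the rate appears to be new even for the weakly asymmetric simple exclusion process. The estimate persists on rings and time intervals of polynomially growing macroscopic size. It therefore yields Tracy–Widom fluctuations at asymmetries polynomially larger than the critical one.

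**Contents**

1. Introduction
2. An Almost Invariant Measure
3. Rewriting Local Functions in Divergence Form
4. Uniform Bounds along the Dynamics
5. Construction of the Driving Noise
6. Comparison with the Stochastic Heat Equation
7. Proof of Theorem 1.1

Appendix A. The Poisson Equation for Potentials

Appendix B. Some Gaussian Couplings

## 1. Introduction

Singular stochastic PDEs are defined through approximations, and they owe their physical interest to the microscopic systems that converge to them. For the KPZ equation
$$\partial_tH=\partial_y^2H+\lambda(\partial_yH)^2+\sqrt{2\chi}\,\xi, \tag{1.1}$$
Gerencsér, Hsu and Steele [GHS26] recently showed that mollifying the noise at scale $\varepsilon$ produces an error of exact order $\varepsilon^{1/2}$. They single out discrete approximations as a setting where rates are especially relevant, and leave it open.

Here we determine the rate for lattice gases, the discrete models from which (1.1) was first rigorously derived [BG97]. The lattice spacing $1/n$ plays the role of $\varepsilon$.

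Let $\eta\in\{0,1\}^{\mathbb Z_N}$. Write $\tau_x$ for translations, $\eta^b$ for $\eta$ with the values at $b$ and $b+1$ exchanged, and $\nabla_bF(\eta)=F(\eta^b)-F(\eta)$. Given a local function $a$, consider the generator
$$L=\sum_{b\in\mathbb Z_N}c_b\nabla_b,\qquad c_b=1+\gamma\,\tau_ba,\qquad \gamma=n^{-1/2},$$
on the set $\Omega$ of configurations with $\rho N$ particles. The choice $a=\eta_1-\eta_0$ gives the weakly asymmetric simple exclusion process (WASEP).

The height function satisfies $h_0(0)=0$ and $h_x-h_{x-1}=\bar\eta_x:=\eta_x-\rho$. An exchange at $b$ adds $\eta_{b+1}-\eta_b$ to $h_b$. We write $h(t,z)$ for its linear interpolation. With $\pi_\rho$ the Bernoulli product measure, set
$$J(\rho)=\pi_\rho[a\,(\eta_1-\eta_0)],\qquad \lambda=\tfrac12J''(\rho),\qquad \chi=\rho(1-\rho).$$
Fix an integer $R\ge2$. We call $(a,\rho)$ *admissible* if $a$ depends only on $\eta_{-R},\dots,\eta_R$ and
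$$|a|\le R,\qquad 1/R\le\rho\le1-1/R,\qquad |\lambda|\ge1/R.$$
The pair may depend on $n$. For constants $v_n$ and $C_n$, the rescaled height is
$$H_n(t,y)=n^{-1/2}\,h\big(n^2t,\,n(y-v_nt)\big)-C_nt,\qquad y\in\mathbb R/\tfrac Nn\mathbb Z .$$
Solutions of (1.1) are Cole–Hopf solutions: $e^{\lambda H}$ solves the Itô equation $\partial_tU=\partial_y^2U+\lambda\sqrt{2\chi}\,U\xi$.

Three features separate this problem from that of [GHS26].

- No white noise is given. It has to be built from jumps whose intensity depends on the solution.
- The nonlinearity only emerges after averaging in time. The error made in this averaging has to be controlled at the order $n^{-1/2}$ that we aim for.
- For general $a$ the invariant measure is unknown, so the usual equilibrium estimates on time averages are unavailable.

Our main result is that none of these affects the exponent.

**Theorem 1.1.** *For every $\kappa>0$ there is $\delta=\delta(R,\kappa)>0$ with the following property. Let $n\ge4R^2$ and $n\le N\le n^{1+\delta}$, and let $(a,\rho)$ be admissible with $\rho N\in\mathbb N$. Suppose that the law of $\eta(0)$ has density at most $\exp(n^\delta)$ with respect to the uniform measure on $\Omega$.*

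*Then there are constants $v_n=\sqrt n\,(J'(\rho)+o(1))$ and $C_n=n(J(\rho)+o(1))$, independent of $N$ and of the initial law, such that the following holds. For every $q\ge1$ one can couple $H_n$ with the solution $H$ of (1.1) started from $H_n(0,\cdot)$ so that*
$$\mathbb P\Big(\sup_{t\le n^\delta}\sup_y|H_n(t,y)-H(t,y)|>n^{-1/2+\kappa}\Big)\le C(R,\kappa,q)\,n^{-q}.$$

*The exponent $1/2$ is sharp: under every coupling, the supremum is at least $\frac12n^{-1/2}$ with probability at least $1-e^{-n^2}$.*

Because the bound is polynomial, it reaches beyond the scale on which the KPZ equation lives.

**Corollary 1.2.** *Fix an admissible pair with $\rho$ rational, and let $\delta=\delta(R,1/4)$. Let $N\asymp n^{1+\delta/2}$ with $\rho N\in\mathbb N$, and let $\eta(0)$ be uniform among the configurations with $\max_x|h_x(0)|\le\sqrt n$. If $T_n\to\infty$ and $T_n\le n^{\delta/4}$, then for suitable constants $b_n$,*
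$$\frac{H_n(T_n,0)-b_n}{(\lambda\chi^2T_n/4)^{1/3}}$$
*converges in law to the GOE Tracy–Widom distribution.*

In terms of the microscopic time $t=n^2T_n$, this covers asymmetries $\gamma=t^{-1/4+\delta'}$ for small $\delta'>0$.

*Remark 1.3.* The lower bound in Theorem 1.1 comes from the jumps of $H_n$, but the same order also appears for smooth observables. Take the stationary WASEP with $N=n$ and $\rho$ bounded away from $1/2$. Let $\varphi$ be smooth with $\int\varphi=0\ne\int\varphi^3$, and put $X=\int H_n(t,\cdot)\varphi'$.

Since $\eta(n^2t)$ is uniform on $\Omega$, the variable $X$ has bounded moments and
$$\mathbb EX^3=-\gamma\Big(\chi(1-2\rho)\int\varphi^3+o(1)\Big).$$
By Hölder's inequality, $\|X-Y\|_{L^2}\gtrsim n^{-1/2}$ for every centred Gaussian $Y$. This includes the same observable of the stationary KPZ solution.

*Remark 1.4.* The assumption on $\eta(0)$ allows every continuous macroscopic profile vanishing at the origin: condition the uniform measure on a slowly shrinking neighbourhood of that profile. It does not allow a deterministic microscopic configuration. We do not remove the factor $n^\kappa$. Unlike [GHS26], we also do not identify a limit law for the error, which here depends on the choice of coupling.

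### 1.1. Other Techniques

Bertini and Giacomin [BG97] proved convergence for the WASEP using Gärtner's exact transform [Gä88]. Huang, Matetski and Weber [HMW25] treated that model by regularity structures. Energy solutions [GJ14, GP18] cover gradient models in equilibrium, by compactness. Hairer and Quastel [HQ18] proved universality for continuum growth models.

Approximate Gärtner transforms were developed by Dembo and Tsai [DT16] and by Yang. The closest setting to ours is [Ya24]. There the configuration-dependent part of the rates has size $n^{-1}$ and deterministic initial data are allowed. That paper predicts that at size $n^{-1/2}$ this part changes the coefficient $\lambda$. Density assumptions like ours are used in [Ya26]. These works concern convergence itself, and we know of no earlier sharp rate for a lattice gas.

Several of our tools have antecedents.

- The multiscale decomposition in Section 3 follows [GJ14].
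- Corrected reference measures go back to the non-gradient method [FUY96].
- Estimates relative to a non-invariant reference measure are central to [JM18, Ya24].
- Appendix A uses the compactness method of [AL87].
- The conditioning in Appendix B is in the spirit of [BLW14], which extends [KMT75] to dependent variables.

### 1.2. Strategy of Proof

In Section 2 we construct a Gibbs measure $\nu=e^G\pi_\rho$ that is almost invariant. The potential $G$ is an expansion to fourth order in $\gamma$, truncated at a range $\ell$ slightly below $\sqrt n$. Two estimates make this accurate enough. The first order leaves an error of size almost $\gamma\ell^{-4}$, because there are no symmetric, translation invariant harmonic polynomials of degree one or two. Each further order gains a factor $\gamma\ell$, by a second derivative estimate for the symmetric dynamics.

In Section 3 we write two functions as divergences with respect to $\nu$, up to constants and small errors. One is the defect of invariance of $\nu$. The other is the error term in the equation for $Z\approx e^{\lambda\gamma h}$. In Section 4 a single energy estimate shows that the dynamics avoids all very unlikely configurations, and that the error term has the optimal size.

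Section 5 constructs the white noise, one unit of microscopic time after another, so that Itô calculus remains available. We couple the spatial partial sums of the martingale increments of $Z$, rather than those of $h$. The coupling error is then tested only against the heat kernel, and never against the rough function $Z$. This avoids a product of the kind responsible for variance blow-up in [GHS26].

Section 6 compares $Z$ with the stochastic heat equation on windows slightly shorter than macroscopic. Section 7 adds up the errors using the comparison principle.

### 1.3. Notations and Conventions

We fix $\kappa\in(0,10^{-3}]$ and prove the theorem with $10\kappa$ in place of $\kappa$. We take $n$ large and $n\le N\le n^{1.001}$, and set
$$\beta=3.9,\qquad \ell=\lfloor n^{0.48}\rfloor,\qquad K=\lfloor n^{1-\kappa}\rfloor,\qquad \Lambda_k=\{-k,\dots,k\}.$$
We write $\pi=\pi_\rho$ and $S=\sum_b\nabla_b$. Sums over scales $k$ run over powers of two.

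Implicit constants may depend on $R$, $\kappa$ and moment exponents. We write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\theta>0$ there is $c>0$ such that $\pi(|X|>n^\theta Y)\le\exp(-n^c)$ for large $n$.

The functions $\psi_A=\prod_{x\in A}\bar\eta_x/\sqrt\chi$ are orthonormal in $L^2(\pi)$. A *polynomial* is a finite sum $f=\sum_Af(A)\psi_A$ whose degree is bounded in terms of $R$ and $\kappa$. We write $\|f\|$ for its $L^2(\pi)$ norm and $M_m(f)=\sum_{|A|=m}f(A)$ for its *masses*. Hypercontractivity, $\|f\|_{L^p}\le(Cp)^{\deg f/2}\|f\|$ [OD14, Chapter 10], gives
$$\|fg\|\lesssim\|f\|\,\|g\|,\qquad f\prec\|f\|. \tag{1.2}$$

Suppose $f$ is supported in a set $\Lambda$, and let $\Pi$ be conditional expectation given the particle number in $\Lambda$. Then $\Pi f$ is the average of $f$ over permutations of $\Lambda$. It is therefore a polynomial, and
$$\|\Pi f\|^2=\sum_m\binom{|\Lambda|}{m}^{-1}M_m(f)^2,\qquad |M_m(f)|\le|\Lambda|^{m/2}\|f\|. \tag{1.3}$$

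## 2. An Almost Invariant Measure

A *potential* is a translation invariant function $F$ on finite subsets of $\mathbb Z$, of bounded degree, which vanishes on sets whose diameter exceeds some *range*. On any sufficiently large ring $\mathbb Z_{N'}$ it defines the function $N'F(\emptyset)+\sum_{A\ne\emptyset}F(A)\psi_A$. We set
$$\|F\|_*^2=\sum_{\min A=0}F(A)^2,\qquad M_m(F)=\sum_{\min A=0,\ |A|=m}F(A),\qquad M_0(F)=F(\emptyset).$$
Thus the variance of $F$ on $\mathbb Z_{N'}$ is $N'\|F\|_*^2$. The operator $S$ acts by $SF(A)=\sum_b(F(A^b)-F(A))$.

For a polynomial $f$, let $[f]$ be the potential $\sum_x\tau_xf$. A set of bounded size has $O(m)$ translates that meet $\Lambda_m$. By Cauchy–Schwarz,
$$\|[f]\|_*\lesssim\sqrt m\,\|f\|\quad\text{if every non-constant monomial of }f\text{ meets }\Lambda_m. \tag{2.1}$$

For $\nu=e^G\pi$ we have $\int LF\,d\nu=\int VF\,d\nu$ for all $F$, where
$$V=\sum_b\big(c_b(\eta^b)e^{\nabla_bG}-c_b(\eta)\big).$$
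The aim of this section is to make $V$ small.

**Proposition 2.1.** *There is a potential $G$ of range $O(\ell)$, without constant or linear terms, such that*
$$\sum_{A\ni0,\ \operatorname{diam}A\ge m}G(A)^2\lesssim\gamma^2m^{-3}\qquad(m\ge1). \tag{2.2}$$
*Moreover $V=\mathrm{const}+\sum_x\tau_xr+O_\prec(n^{-2.3})$, where $r$ is a polynomial supported in $\Lambda_{C\ell}$ with $\|r\|\lesssim\gamma\ell^{-\beta-1/2}$.*

We need two lemmas. Say that $F$ has *type $s$* if $F=\sum_{k\lesssim\ell}F_k$, where $F_k$ has range $O(k)$ and $\|F_k\|_*\lesssim k^{-s}$. The first lemma is proved in Appendix A.

**Lemma 2.2.** *Let $0<s\le\beta$ with $2s\notin\mathbb Z$. Suppose that $F$ has type $s$ and $|M_m(F)|\lesssim\ell^{(m-1)/2-s}$ for $m\ge1$. Then there is $g=\sum_{k\lesssim\ell}g_k$, without constant or linear terms, such that $g_k$ has range $O(k)$ and*
$$\|Sg_k\|_*+k^{-2}\|g_k\|_*\lesssim k^{-s},\qquad \|Sg+F\|_*\lesssim\ell^{-s}.$$

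The second lemma improves on (2.1), which would give $k^{3/2}$ in place of $\sqrt m\,k$.

**Lemma 2.3.** *Let $g$ have range $O(k)$ and satisfy $\|Sg\|_*+k^{-2}\|g\|_*\le1$. Then $\|\nabla_0g\|\lesssim k$. If $w$ is a polynomial supported in $\Lambda_m$ with $1\le m\lesssim k$, then*
$$\|[w\nabla_0g]\|_*\lesssim\sqrt m\,k\,\|w\|.$$

*Proof.* The first claim follows from $\|\nabla_0g\|^2=2\langle g,-Sg\rangle_*$.

Next we square the generator, as in [Kn88]. With $T_b=-\nabla_b-\nabla_{b+1}$, the identity $\nabla_b^2=-2\nabla_b$ gives
$$S^2=\sum_b(T_b^2-T_b)+\sum_{|b-b'|\ge2}\nabla_b\nabla_{b'} .$$
In the irreducible representations of the permutations of three sites, $T_b$ has eigenvalues in $\{0,1,3,4\}$. Hence $T_b^2\ge T_b$. For $|b-b'|\ge2$ we also have $\langle g,\nabla_b\nabla_{b'}g\rangle=\frac14\|\nabla_b\nabla_{b'}g\|^2$. Working on a large ring and dividing by its size, we obtain
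$$\sum_{|b|\ge2}\|\nabla_b\nabla_0g\|^2\le4. \tag{2.3}$$

Write $\nabla_0g=(\psi_{\{0\}}-\psi_{\{1\}})P$, where
$$P=\sum_{B\cap\{0,1\}=\emptyset}\big(g(B\cup\{1\})-g(B\cup\{0\})\big)\psi_B,\qquad\|P\|\lesssim k.$$
Put $d_x=\sum_{B\ni x}P(B)^2$. Then $\sum_xd_x\lesssim k^2$ and
$$|d_x-d_{x+1}|\le\|\nabla_xP\|\big(\sqrt{d_x}+\sqrt{d_{x+1}}\big).$$
Sum this inequality outwards from $x$ to infinity. Cauchy–Schwarz and (2.3) give $d_x\lesssim k$ for every $x$.

Split $P=P'+P''$, where $P'$ collects the monomials that meet $\Lambda_m$. We have just shown $\|P'\|^2\lesssim mk$. Write $w(\psi_{\{0\}}-\psi_{\{1\}})=\bar w+w'$, with $\bar w$ constant and $w'$ centred. Every monomial of $w'P''$ meets $\Lambda_m$, so (1.2) and (2.1) give
$$\|[w'P'']\|_*\lesssim\sqrt m\,\|w\|\,k,\qquad\|[w'P']\|_*\lesssim\sqrt k\,\|w\|\sqrt{mk}.$$

It remains to bound $[P]$. For $B\neq\emptyset$, telescoping gives
$$[P](B)=\sum_{b:\ b,b+1\notin B}\big(g(B\cup\{b+1\})-g(B\cup\{b\})\big)=\sum_{[x,y]}\big(g(B\cup\{x-1\})-g(B\cup\{y+1\})\big),$$
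where $[x,y]$ runs over the maximal intervals in $B$. The two sets in each term are joined by a bounded number of exchanges. Each exchange is used by a bounded number of terms. Therefore $\|[P]\|_*^2\lesssim\langle g,-Sg\rangle_*\lesssim k^2$. ∎

*Proof of Proposition 2.1.* Put $s_j=\beta+1-j$, and look for $G=\sum_{j=1}^4\gamma^jG_j$. Regarding $\gamma$ as a variable with $\ell$ fixed, expand $V=\sum_{j\ge1}\gamma^jV_j$. Then $V_j=SG_j+F_j$, where $F_j$ depends only on the $G_i$ with $i<j$, and $G_j=0$ for $j>4$.

We construct $G_j=\sum_kG_{j,k}$ for $j\le4$ by induction, with $G_{j,k}$ of range $O(k)$ and
$$\|SG_{j,k}\|_*+k^{-2}\|G_{j,k}\|_*\lesssim k^{-s_j},\qquad\|V_j\|_*+\sqrt\ell\,|M_0(V_j)|\lesssim\ell^{-s_j}. \tag{2.4}$$

*Step 1: $F_j$ has type $s_j$ for $j\le6$.* Let $\tilde a(\eta)=a(\eta^0)$. The potential $F_1=[\tilde a-a]$ has bounded range.

For $j\ge2$, the potential $F_j$ is a linear combination of terms $[f]$. Here $f$ is a product of at least two factors, each of which is some $\nabla_0G_i$ (of order $i$) or $\tilde a$ (of order one). The orders add up to $j$, and $\tilde a$ occurs at most once.

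Decompose each $G_i$ into scales. By Lemma 2.3, $\|\nabla_0G_{i,k}\|\lesssim k^{i-\beta}$. Single out a factor $\nabla_0G_{i,k}$ of largest scale. The other factors have total order $j-i$.

If $j-i=1$, the other factor is $\tilde a$ or $\nabla_0G_{1,m}$ with $m\le k$. Lemma 2.3 bounds the sum of these terms by
$$C\sum_m\sqrt m\,m^{1-\beta}\,k^{1-s_{j-1}}\lesssim k^{-s_j}.$$

If $j-i\ge2$, a factor of order $i'$, summed over scales up to $k$, has norm $O(k^{\max(0,i'-2)})$. The product of the other factors thus has norm $O(k^{j-i-2})$. By (2.1), the contribution is at most $C\sqrt k\,k^{i-\beta}k^{j-i-2}\lesssim k^{-s_j}$.

*Step 2: the masses of $F_j$.* Work on a ring of size $N'=C\ell$, with $C$ large. Let $\Pi$ denote conditioning on the particle number. Since $L$ conserves this number, $\Pi(Ve^G)=0$ for every $\gamma$.

Write $e^G=\sum_i\gamma^iE_i$. On this ring (2.4) gives $\|E_i\|\lesssim\ell^i$ and $\|V_i\|\lesssim\ell^{1/2-s_i}$ for $i<j$. As $\Pi S=0$,
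$$\|\Pi F_j\|\le\sum_{1\le i<j}\|V_iE_{j-i}\|\lesssim\ell^{1/2-s_j}.$$
On the ring, $F_j$ has masses $N'M_m(F_j)$. So (1.3) yields $|M_m(F_j)|\lesssim\ell^{(m-1)/2-s_j}$ for all $m\ge0$. Lemma 2.2 now provides $G_j$ satisfying (2.4).

*Step 3: conclusion.* Since $\gamma\ell\le1$, we have $\gamma^j\|G_{j,k}\|_*\lesssim\gamma k^{2-\beta}$. This gives (2.2).

For $j=5,6$ we have $s_j<0$, so Step 1 already gives $\|V_j\|_*\lesssim\ell^{-s_j}$. Hence $\|\sum_{j\le6}\gamma^jV_j\|_*\lesssim\gamma\ell^{-\beta}$. Take the monomials of this potential with $\min A=0$, and average them over $\ell$ consecutive translations. The translates are orthogonal, so the result is a polynomial $r$ with the stated norm.

Finally, $\nabla_0G_i\prec\ell^{i/40}$ for $i\le4$. The Taylor remainder of order seven in $V$ is therefore $\prec N(\gamma\ell^{1/40})^7\le n^{-2.3}$. ∎

From now on, $G$ and $\nu=e^G\pi$ are fixed. We do not normalise $\nu$.

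## 3. Rewriting Local Functions in Divergence Form

Let $|\mu|\lesssim\gamma$, and define
$$S_k=\sum_{b=-k}^{k-1}\nabla_b,\qquad G^{(k)}=\sum_{A\cap\Lambda_k\ne\emptyset}G(A)\psi_A,\qquad\Gamma_k=G^{(k)}+\mu\sum_{x=-k}^0\bar\eta_x .$$
Let $\mathsf e_\mu=(e^{\mu\bar\eta_1}-e^{-\mu\bar\eta_0})/(2\mu)$, extended by continuity to $\mu=0$. This polynomial has degree one, with $M_0=O(\gamma)$ and $M_1=\sqrt\chi+O(\gamma)$.

**Definition 3.1.** A polynomial $f$ belongs to $\mathcal P(\vartheta)$ if $f=\sum_{k\lesssim K}f_k$, where $f_k$ is supported in $\Lambda_k$ and
$$\|f_k\|\prec\vartheta k^{-3/2},\qquad M_2(f)\prec\vartheta K^{-1/2}.$$

**Proposition 3.2.** *For $f\in\mathcal P(\vartheta)$ there are constants $\alpha_0,\alpha_1$ and polynomials $u_k$ supported in $\Lambda_k$, for $k\lesssim K$, such that*
$$f=\alpha_0+\alpha_1\mathsf e_\mu+\sum_ke^{-\Gamma_k}S_ku_k+O_\prec(\vartheta K^{-3/2}),\qquad\sum_{b=-k}^{k-1}(\nabla_bu_k)^2\prec\frac{\vartheta^2}{k}. \tag{3.1}$$
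*Moreover $M_m(f-\alpha_0-\alpha_1\mathsf e_\mu)\prec\vartheta n^{-\kappa/2}$ for $m=0,1$.*

*Proof.* We prove (3.1) with an extra term $f'\in\mathcal P(\vartheta n^{-\kappa/2})$ on the right. Repeating the argument $\lceil3/\kappa\rceil$ times then absorbs this term into the error.

We have $M_0(f),M_1(f)\prec\vartheta$. After subtracting multiples of $1$ and $\mathsf e_\mu$, we may assume that both vanish. Let $f_{\le k}=\sum_{k'\le k}f_{k'}$. Then
$$M_m(f_{\le k})\prec\vartheta k^{(m-3)/2}\qquad\text{for all }m.$$
For $m\ge3$, this follows by summing (1.3) over $k'\le k$. For $m\le2$, subtract the sum over $k'>k$ from $M_m(f)$.

Let $\Pi_k$ denote conditioning on the particle number in $\Lambda_k$. By (1.3), $\|\Pi_kf_{\le k}\|\prec\vartheta k^{-3/2}$. Define
$$g_k=f_k+\Pi_{k/2}f_{\le k/2}-\Pi_kf_{\le k},$$
omitting the middle term for $k=1$. Then $\Pi_kg_k=0$ and $\|g_k\|\prec\vartheta k^{-3/2}$. Summing up to a top scale of order $K$ gives $f=\sum_kg_k+O_\prec(\vartheta K^{-3/2})$.

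The operator $S_k$ preserves degree, and has spectral gap at least $ck^{-2}$ at every particle number [Qu92]. Hence $g_k=S_ku_k$ for a polynomial $u_k$ with
$$\sum_{b=-k}^{k-1}\|\nabla_bu_k\|^2\lesssim k^2\|g_k\|^2\prec\vartheta^2/k.$$
By (1.2), this gives the second bound in (3.1).

It remains to treat $\sum_k(1-e^{-\Gamma_k})g_k$. Sort the monomials of $\Gamma_k$ by diameter and use (2.2). This gives a dyadic decomposition $\Gamma_k=\sum_{m\ge k}\Gamma_{k,m}$, with $\Gamma_{k,m}$ supported in $\Lambda_{2m}$ and
$$\|\Gamma_{k,m}\|\lesssim\gamma\sqrt k\,(k/m)^{3/2}.$$
In particular $\Gamma_k\prec\gamma\sqrt K\le n^{-\kappa/2}$. Up to $O_\prec(n^{-2})$, we may thus replace $1-e^{-\Gamma_k}$ by its Taylor polynomial of order $\lceil4/\kappa\rceil$. Let $f'$ be the resulting sum.

It has $(\log n)^{O(1)}$ terms, each a product of some $g_k$ with at least one factor $\Gamma_{k,m}$. If $m$ is the largest scale in such a term, the term is supported in $\Lambda_{2m}$ and has norm
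$$\prec\gamma\sqrt k\,\vartheta m^{-3/2}\lesssim\vartheta n^{-\kappa/2}m^{-3/2}.$$
By (1.3), its second mass is $\prec\gamma\vartheta\le\vartheta n^{-\kappa/2}K^{-1/2}$. Hence $f'\in\mathcal P(\vartheta n^{-\kappa/2})$.

The constants produced in later rounds are $\prec\vartheta n^{-\kappa/2}$, which proves the last claim. ∎

We apply the proposition twice.

*The defect of invariance.* The polynomial $r$ of Proposition 2.1 belongs to $\mathcal P(\vartheta)$ with $\vartheta=\ell^{1/2-\beta}\asymp n^{-1.632}$. Indeed, $\|r\|\lesssim\vartheta\ell^{-3/2}$ and $|M_2(r)|\lesssim\ell\|r\|\lesssim\gamma\vartheta$. Here we take $\mu=0$.

*The Gärtner transform.* Now, and for the rest of the paper, let $\mu=\lambda\gamma$. Write $\Delta$ for the discrete Laplacian. A direct computation gives $(L-\Delta)e^{\mu h_x}=\gamma^2e^{\mu h_x}\tau_xf$, where
$$\gamma^2f=(e^{\mu\bar\eta_1}-1)(e^{-\mu\bar\eta_0}-1)+\gamma a\,(e^{\mu(\eta_1-\eta_0)}-1).$$
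Thus $f=-\lambda^2\bar\eta_0\bar\eta_1+\lambda a(\eta_1-\eta_0)+O(\gamma)$. Since $\pi_{\rho'}[f]=\sum_mM_m(f)\big((\rho'-\rho)/\sqrt\chi\big)^m$, we find
$$M_2(f)=\chi\big(-\lambda^2+\tfrac12\lambda J''(\rho)\big)+O(\gamma)=O(\gamma).$$
So $f\in\mathcal P(1)$. Proposition 3.2 gives constants $\alpha_0=\lambda J(\rho)+o(1)$ and $\alpha_1=\lambda J'(\rho)+o(1)$. Set
$$Z(t,z)=e^{\mu h(t,z)-\gamma^2\alpha_0t},\qquad v=\gamma\alpha_1/\lambda,\qquad\bar f=f-\alpha_0-\alpha_1\mathsf e_\mu .$$
Then, for martingales $\mathcal M_x$ without common jumps,
$$dZ_x=\Big(\Delta Z_x+\frac v2(Z_{x+1}-Z_{x-1})\Big)dt+\gamma^2Z_x\,\tau_x\bar f\,dt+d\mathcal M_x. \tag{3.2}$$
The constants of Theorem 1.1 are $v_n=nv$ and $C_n=n\alpha_0/\lambda$.

## 4. Uniform Bounds along the Dynamics

Partition $\mathbb Z_N$ into arcs of length between $K$ and $2K$. Let $y^*$ be the left endpoint of the arc containing $y$, and put $\omega_y=Z_y/Z_{y^*}$. Define
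$$\phi=\int_0^1e^{sS}(\eta_1-\eta_0)^2\,ds.$$
This function has degree at most two and mean $2\chi$. Its coefficients evolve as an exclusion process with at most two particles, so they are summable with exponential tails.

**Definition 4.1.** The good set $\mathcal G\subset\Omega$ is defined by the following conditions.

- **(G1)** $|G|\le n^{3\delta}$.
- **(G2)** $|\nabla_bG|\le1$ and $|\tau_yG^{(k)}|\le1$ for all $b,y$ and all scales $k$ in use. The error in Proposition 2.1 is at most $n^{-2.2}$. In both applications of Proposition 3.2, all translates of the two $\prec$ bounds in (3.1) hold as inequalities with a factor $n^\kappa$.
- **(G3)** $\gamma|h_x-h_y|\le n^{-\kappa/4}$ whenever $|x-y|\le2K$.
- **(G4)** $\big|\sum_{y\in I}\omega_y^2(\tau_y\phi-2\chi)\big|\le n^\kappa\sqrt{|I|}$ for every interval $I$ contained in an arc.

Put $t_{\max}=2n^{2+\delta}$. We say that an event is *overwhelming* if its complement has probability $O(n^{-q})$ for every $q$. The main result of this section is the following.

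**Proposition 4.2.** *If $\delta=\delta(R,\kappa)\le\kappa/10$ is small enough, then under the assumptions of Theorem 1.1 the following hold.*

*(i) With overwhelming probability, $\eta(t)\in\mathcal G$ for all $t\le t_{\max}$.*

*(ii) Let $t_0\le t_1\le t_{\max}$. Let $\varphi_s(y)$ and $B_s(y)>0$ be bounded deterministic functions, and put $\Phi=|\varphi|B$. With overwhelming probability, if $Z_y(s)\le B_s(y)$ for all $y$ and $s\in[t_0,t_1]$, then*
$$\Big|\int_{t_0}^{t_1}\sum_y\varphi_s(y)Z_y\,\tau_y\bar f\,ds\Big|\le n^{2\kappa}\Big(\int_{t_0}^{t_1}\|\Phi_s\|_{\ell^2}^2\,ds\Big)^{1/2}+\frac{n^{\kappa}}{K^{3/2}}\int_{t_0}^{t_1}\|\Phi_s\|_{\ell^1}\,ds .$$

We begin with a static estimate.

**Lemma 4.3.** *For small $\delta$ we have $\pi(\Omega\setminus\mathcal G)\le\exp(-n^{4\delta})$.*

*Proof.* In this proof $c>0$ depends on $R$ and $\kappa$, but not on $\delta$. By (1.2) and a union bound, (G2) and (G3) fail with probability at most $\exp(-n^c)$.

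For (G4), assume (G3) and let $m=\lfloor n^{\kappa/4}\rfloor$. Discard the first $2m$ sites of the arc, truncate $\phi$ to $\Lambda_m$, and replace $\omega_y$ by $\min(\omega_{y-2m},2)$. The total error is $O(m+\gamma m|I|)=O(m\sqrt{|I|})$. Along each residue class modulo $4m$, the new terms are bounded martingale differences under $\pi$. By Azuma's inequality, (G4) fails with probability at most $\exp(-n^c)$.

For (G1), group the monomials of $G$ by position into blocks of length $C\ell$. The block sums are centred, and only neighbouring blocks are dependent. Each has variance $O(\gamma^2\ell)$. So all are at most $n^{-1/4}$ in absolute value, outside an event of probability $\exp(-n^c)$. Their variances add up to $O(n^\delta)$. After truncation and splitting into three independent families, Bernstein's inequality gives
$$\pi(|G|>n^{3\delta})\lesssim\exp(-cn^{5\delta})+\exp(-n^c).$$
It suffices to take $\delta<c/5$. ∎

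The state of the height process is $(\eta,h_0)\in\Omega\times\mathbb Z$, on which each exchange acts as an involution. We extend $\nu$ to this space by counting measure in $h_0$. Call a family of functions $Y=(Y_b)$ a *flow* if $e^GY_b$ changes sign under the exchange at $b$. Write $|Y|^2=\sum_bY_b^2$.

Let $u_k$ come from either application of Proposition 3.2. Let $\theta_{y,k}$ be functions that are invariant under exchanges within $y+\Lambda_k$. Since $G-\tau_yG^{(k)}$ does not depend on the sites in $y+\Lambda_k$,
$$Y_b=\sum_{y,k:\ -k\le b-y<k}\theta_{y,k}\,e^{-\tau_yG^{(k)}}\nabla_b\tau_yu_k$$
is a flow. By Cauchy–Schwarz and (G2), on $\mathcal G$ we have
$$\sum_bY_b=\sum_{y,k}\theta_{y,k}\,\tau_y\big(e^{-G^{(k)}}S_ku_k\big),\qquad|Y|^2\lesssim n^\kappa(\log n)^2\,\vartheta^2\sum_y\max_k\theta_{y,k}^2. \tag{4.1}$$

Let $\partial\mathcal G$ be the set of configurations in $\mathcal G$ from which one exchange leads out of $\mathcal G$. Lemma 4.3, (G1) and $\pi(\Omega)\gtrsim N^{-1/2}$ give, on $\Omega$,
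$$\nu(\partial\mathcal G)\le\exp(-\tfrac12n^{4\delta}),\qquad\nu(\mathcal G)\ge\exp(-2n^{3\delta}). \tag{4.2}$$

**Lemma 4.4.** *There is a flow $X$ such that $V=\sum_bX_b+O(n^{-2.1})$ and $|X|^2\le n^{-2.1}$ on $\mathcal G$.*

*Proof.* Apply (4.1) to $r$, with $\theta_{y,k}=1$. On $\Omega$ we have $\sum_x\tau_x\mathsf e_0=0$. Both $n^{2\kappa}N\vartheta^2$ and $n^\kappa N\vartheta K^{-3/2}$ are at most $n^{-2.1}$. This proves the claim up to an additive constant in $V$.

To bound that constant, integrate over $\mathcal G$ against $\nu$. In $\int_{\mathcal G}V\,d\nu=\int L\mathbf 1_{\mathcal G}\,d\nu$ and in $\sum_b\int_{\mathcal G}X_b\,d\nu$, only exchanges that cross the boundary of $\mathcal G$ contribute. Since $|\nabla_bG|\le1$ on $\mathcal G$, both quantities are $O(N\nu(\partial\mathcal G))$. By (4.2), the constant is $O(n^{-2.1})$. ∎

Let $\zeta$ be the exit time of $\eta$ from $\mathcal G$.

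**Lemma 4.5.** *Let $Y_s$ be a time-dependent flow with $|Y_s|\le y(s)$ on $\mathcal G$, where $y$ is bounded. For $t\le t_{\max}$ and $F\in L^2(\nu)$,*
$$\mathbb E\Big[e^{\int_0^t\sum_bY_{b,s}\,ds}F(\eta(t),h_0(t));\ t<\zeta\Big]\le\exp\Big(n^{3\delta}+2\int_0^ty(s)^2\,ds\Big)\|F\mathbf 1_{\mathcal G}\|_{L^2(\nu)} .$$

*Proof.* Let $u_s$ vanish outside $\mathcal G$ and solve $-\partial_su=Lu+\sum_bY_bu$ on $\mathcal G$, with $u_t=F\mathbf 1_{\mathcal G}$. By the Feynman–Kac formula, the left-hand side is the mean of $u_0$ under the initial law.

Since $2uLu=L(u^2)-\sum_bc_b(\nabla_bu)^2$,
$$-\frac d{ds}\|u\|^2_{L^2(\nu)}=\int\Big(V+2\sum_bY_b\Big)u^2\,d\nu-\sum_b\int c_b(\nabla_bu)^2\,d\nu .$$
For any flow $W$, antisymmetry gives $\int W_b\,u\,(u+\nabla_bu)\,d\nu=0$. Therefore
$$\int W_bu^2\,d\nu\le\frac12\int W_b^2u^2\,d\nu+\frac12\int(\nabla_bu)^2\,d\nu .$$
Take $W=X+2Y$, and use $c_b\ge\frac12$ and Lemma 4.4. We obtain
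$$-\frac d{ds}\|u\|^2_{L^2(\nu)}\le\big(4y(s)^2+Cn^{-2.1}\big)\|u\|^2_{L^2(\nu)} .$$
Now $n^{-2.1}t_{\max}\le1$. On $\mathcal G$, the initial law has density at most $C\sqrt N\exp(n^\delta+n^{3\delta})$ with respect to $\nu$. Gronwall's lemma and Cauchy–Schwarz finish the proof. ∎

*Proof of Proposition 4.2.* With overwhelming probability, $|h_0|\le n^3$ up to time $t_{\max}$. We include this restriction in $F$, which costs only a polynomial factor in $\|F\|_{L^2(\nu)}$.

(i) The total jump rate is at most $2N$, so
$$\mathbb P(\zeta\le t_{\max})\le\mathbb P(\eta(0)\notin\mathcal G)+2N\int_0^{t_{\max}}\mathbb P(\eta(t)\in\partial\mathcal G,\ t<\zeta)\,dt .$$
Lemma 4.3 controls the first term. Lemma 4.5 with $Y=0$, together with (4.2), controls the second.

(ii) Insert (3.1) for $\bar f$. By (G2), its error term gives the second term of the bound. For the rest, note that
$$Z_y\,e^{-\tau_y\Gamma_k}=Z_{y-k-1}\,e^{-\tau_yG^{(k)}},$$
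and that exchanges within $y+\Lambda_k$ do not change $Z_{y-k-1}$. Apply (4.1) with
$$\theta_{y,k}=\varphi_s(y)\,Z_{y-k-1}\,\mathbf 1\{Z_{y-k-1}\le2B_s(y)\}$$
for $s\in[t_0,t_1]$, and $\theta=0$ at other times. By (G3), the indicator equals one on the event under consideration.

The resulting flow satisfies $|Y_s|\le y(s):=Cn^{\kappa/2}(\log n)\|\Phi_s\|_{\ell^2}$ on $\mathcal G$. Apply Lemma 4.5 to real multiples of $Y$ and optimise. The probability that $\zeta>t_1$, $|h_0(t_1)|\le n^3$ and
$$\Big|\int\sum_bY_{b,s}\,ds\Big|>n^\kappa\Big(\int y^2\Big)^{1/2}$$
is at most $\exp(3n^{3\delta}-n^{2\kappa}/8)$. ∎

## 5. Construction of the Driving Noise

Realise the dynamics by Poisson clocks of rate two on the bonds. Each ring of a clock carries a uniform mark that decides whether the exchange is accepted. Put $\sigma=\mu\sqrt{2\chi}$ and fix $p\ge3/\kappa$.

**Proposition 5.1.** *The clocks can be coupled with a white noise $\xi$ on $\mathbb R_+\times\mathbb R/N\mathbb Z$ as follows. Let $\mathcal F_m$ be generated by $\eta(0)$, the clocks and $\xi$ up to the integer time $m$. Then the clocks on $(m,m+1]$ are independent of $\mathcal F_m$, and so is the restriction of $\xi$ to this strip. Moreover, the variables*
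$$D_y(m)=\frac{\mathcal M_y(m+1)-\mathcal M_y(m)-\sigma Z_y(m)\,\xi\big((m,m+1]\times[y,y+1)\big)}{Z_{y^*}(m)}$$
*satisfy, on $\{\eta(m)\in\mathcal G\}$,*
$$\mathbb E\Big[\max_{I\text{ interval}}\Big|\sum_{y\in I}D_y(m)\Big|^p\,\Big|\,\mathcal F_m\Big]^{1/p}\lesssim\gamma n^{4\kappa}.$$

*Proof.* We construct one strip at a time. If $\eta(m)\notin\mathcal G$, sample the clocks and the noise independently. Otherwise condition on $\mathcal F_m$ and set
$$\tilde X_y=\frac{\mathcal M_y(m+1)-\mathcal M_y(m)}{\mu Z_{y^*}(m)} .$$
These variables are centred and uncorrelated, and have bounded moments of all orders.

*Step 1: variances.* The bracket of $\mathcal M_y$ has density $Z_y^2c_y(e^{\mu(\eta_{y+1}-\eta_y)}-1)^2$. Hence
$$\mathbb E\tilde X_y^2=\omega_y^2\int_0^1e^{sL}(\eta_{y+1}-\eta_y)^2\,ds+O(\gamma),$$
evaluated at $\eta(m)$. A function $F$ of degree two satisfies $\|(L-S)F\|_\infty\lesssim\gamma\sum_A|F(A)|$. By Duhamel's formula we may thus replace $L$ by $S$, and
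$$\mathbb E\tilde X_y^2=\omega_y^2\,\tau_y\phi+O(\gamma).$$
Put $w_y=2\chi\omega_y^2$, which is of order one by (G3). There are $O(n^{\kappa+\delta})$ arcs. Hence (G4) implies, for every interval $I$,
$$\Big|\,\Big\|\sum_{y\in I}\tilde X_y\Big\|_{L^2}-\Big(\sum_{y\in I}w_y\Big)^{1/2}\Big|\lesssim n^{2\kappa}.$$

*Step 2: locality.* Let $r=\lceil n^{3\kappa}\rceil$, and let $X_y$ be the conditional expectation of $\tilde X_y$ given the clocks within distance $r$ of $y$. More distant clocks can influence $\tilde X_y$ only through a time-ordered chain of $j\gtrsim r$ rings at bounded successive distances. This has probability at most $C^j/j!$. So $X_y-\tilde X_y$ is $O(n^{-10})$ in every $L^q$.

*Step 3: coupling.* Lemma B.2 applies to $(X_y)$. It gives independent variables $Y_y\sim\mathcal N(0,w_y)$ whose partial sums differ from those of $\tilde X$ by $O(rN^{2/p})=O(n^{4\kappa})$ in $L^p$.

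Declare $Y_y/\sqrt{w_y}$ to be the integral of $\xi$ over $(m,m+1]\times[y,y+1)$. Sample the rest of $\xi$ in the strip from its conditional law. ∎

In particular, $\xi$ is a white noise for the filtration generated at time $s$ by $\mathcal F_{\lfloor s\rfloor}$ and $\xi|_{[0,s]}$. Itô integrals against $\xi$ refer to this filtration.

## 6. Comparison with the Stochastic Heat Equation

In microscopic units the limiting equation is
$$\partial_tU=\partial_z^2U+v\,\partial_zU+\sigma U\xi\qquad\text{on }\mathbb R/N\mathbb Z. \tag{6.1}$$

**Proposition 6.1.** *Let $t_0\le n^{2+\delta}$ be an integer, and let $U$ solve (6.1) with $U(t_0)=Z(t_0)$. With probability at least $1-Cn^{4-\kappa p/4}$,*
$$\sup_{t_0\le t\le t_0+K^2}\ \sup_z|\log Z(t,z)-\log U(t,z)|\lesssim\gamma n^{6\kappa}.$$

We first record the heat kernel bounds. Let $\mathsf p_u(x,y)$ be the kernel of the linear drift in (3.2), and $\mathsf q_u(z,z')$ that of $\partial_z^2+v\partial_z$. Let $1\le u\le K^2$ and $|u'-u|\le1$, and put $d=\operatorname{dist}(z',z+vu)$. Then
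$$\mathsf q_u(z,z')\lesssim u^{-1/2}e^{-10d/\sqrt u},\qquad\big|\mathsf p_{u'}(\lfloor z\rfloor,\lfloor z'\rfloor)-\mathsf q_u(z,z')\big|\lesssim u^{-1}e^{-10d/\sqrt u}. \tag{6.2}$$
On $\mathbb Z$ this is the local limit theorem, with the Fourier contour shifted by $10/\sqrt u$. It survives periodisation because $\sqrt u\le N$. The second bound also controls unit increments of $\mathsf p$ in space and time.

*Proof of Proposition 6.1.* Relabel $t_0$ as $0$, and work on the overwhelming event $\eta(0)\in\mathcal G$. We measure all quantities against the weight $w(t,z)=Z(0,z+vt)$. By (G3),
$$w(s,z')\lesssim w(t,z)\,\Theta(s,z'),\qquad\Theta(s,z')=\exp\big(\operatorname{dist}(z',z+v(t-s))/K\big). \tag{6.3}$$
For $t\le K^2$, the factor $\Theta$ is absorbed by the decay in (6.2).

*Step 1: bounds on $U$.* By (G3), $\mathsf q_tZ(0)=(1+o(1))\,w(t,\cdot)$ uniformly. Also
$$\sigma^2\int_0^t\!\!\int\mathsf q_{t-s}(z,z')^2\,\Theta(s,z')^2\,dz'\,ds\lesssim\gamma^2K\le n^{-\kappa}. \tag{6.4}$$
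The Burkholder–Davis–Gundy (BDG) inequality, applied to the mild form of (6.1), thus gives
$$\|U/w\|_{L^p}\lesssim1,\qquad\|(U-\mathsf q_tZ(0))/w\|_{L^p}\lesssim n^{-\kappa/2}.$$
In the same way, increments of $U$ within a unit cell, divided by $w$, are $O\big(\gamma(|z-z'|^{1/2}+|t-t'|^{1/4})\big)$ in $L^p$.

Apply Kolmogorov's criterion and a union bound over at most $n^4$ cells. With the stated probability, $U/w\in[\frac12,2]$ throughout the window, and $\log U$ oscillates by $O(\gamma n^\kappa)$ on each unit cell.

*Step 2: $Z$ almost solves (6.1).* Let $m_*$ be the first integer $m$ such that $\eta(m)\notin\mathcal G$ or $Z_y(m)>4w(m,y)$ for some $y$. Write $\hat Z(t,z)=Z_{\lfloor z\rfloor}(\lfloor t\rfloor)$ and
$$\mathcal E(t,z)=\hat Z(t,z)-\mathsf q_tZ(0)(z)-\sigma\int_0^t\!\!\int\mathsf q_{t-s}(z,z')\,\hat Z(s,z')\,\xi(ds,dz').$$
We claim that, for $t\le K^2$,
$$\|\mathbf 1_{t\le m_*}\,\mathcal E(t,z)/w(t,z)\|_{L^p}\lesssim\gamma n^{5\kappa}. \tag{6.5}$$

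Let $m=\lfloor t\rfloor$ and $x=\lfloor z\rfloor$. The mild form of (3.2) splits $\mathcal E$ into five terms. In each time integral we may insert $\mathbf 1_{s<m_*}$, and then $\hat Z\lesssim w$ on the domain of integration. The bounds below are in $L^p$, after division by $w(t,z)$.

(a) *Initial data.* This term is $\mathsf p_mZ(0)(x)-\mathsf q_tZ(0)(z)$. Since $\log Z(0)$ is $|\mu|$-Lipschitz,
$$|Z(0,z')-w(t,z)|\lesssim\gamma\operatorname{dist}(z',z+vt)\,w(t,z)\,\Theta(0,z').$$
Subtract the constant $w(t,z)$ under both kernels and use (6.2). The term is $O(\gamma)$.

(b) *Drift.* This term is $\gamma^2\int_0^m\sum_y\mathsf p_{m-s}(x,y)Z_y\tau_y\bar f\,ds$. With overwhelming probability, no clock rings more than $n^\kappa$ times in a unit interval. Then $Z_y(s)\le Cw(t,z)\Theta(s,y)$ for $s\le m\le m_*$.

Apply Proposition 4.2(ii) with $\varphi_s(y)=\mathsf p_{m-s}(x,y)$ and $B=2^i\Theta$, simultaneously for all integers $|i|\le n^4$. Choose $i$ with $2^i\asymp Cw(t,z)$. Since
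$$\int\|\varphi_s\Theta\|_{\ell^2}^2\,ds\lesssim K,\qquad\int\|\varphi_s\Theta\|_{\ell^1}\,ds\lesssim K^2,$$
the term is $O(\gamma^2n^{2\kappa}\sqrt K)=O(\gamma n^{2\kappa})$ with overwhelming probability. Its moments are polynomially bounded, so the same bound holds in $L^p$.

(c) *Freezing the kernel in time.* This term is $\sum_y\int_0^m(\mathsf p_{m-s}-\mathsf p_{m-\lfloor s\rfloor})(x,y)\,d\mathcal M_y(s)$. The quadratic variation of $\mathcal M_y$ on $(j,j+1]$ is at most $\gamma^2Z_y(j)^2$ times a variable with bounded moments, and there are no common jumps. By BDG in the filtration of the clocks and by (6.2), the term is at most
$$C\gamma\Big(\sum_{u\ge1}u^{-3/2}\Big)^{1/2}\lesssim\gamma .$$

(d) *Coupling.* This term is $\sum_{j<m}\sum_y\mathsf p_{m-j}(x,y)Z_{y^*}(j)D_y(j)$, a sum of $(\mathcal F_j)$-martingale differences. Sum by parts on each arc, where $Z_{y^*}$ is constant. By (6.2) and Proposition 5.1, the $j$-th difference is $O\big((m-j)^{-1/2}\gamma n^{4\kappa}\big)$. Burkholder's inequality bounds the sum by $C\gamma n^{4\kappa}\sqrt{\log n}$.

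(e) *Changing the kernel.* This term is the Itô integral of $\sigma\hat Z\xi$ against
$$\mathbf 1_{s<m}\,\mathsf p_{m-\lfloor s\rfloor}(x,\lfloor z'\rfloor)-\mathsf q_{t-s}(z,z').$$
After multiplication by $\Theta$, this kernel is bounded in $L^2(ds\,dz')$. For $t-s\ge1$ use (6.2), and for $t-s<1$ bound its two parts separately. So the term is $O(\gamma)$.

This proves (6.5).

*Step 3: conclusion.* Let
$$A=\sup_{t\le K^2,\,z}\|\mathbf 1_{t\le m_*}(\hat Z-U)/w\|_{L^p},$$
which is finite. Subtract the mild form of (6.1) from the definition of $\mathcal E$. By BDG, (6.4) and (6.5),
$$A\lesssim\gamma n^{5\kappa}+n^{-\kappa/2}A,$$
so $A\lesssim\gamma n^{5\kappa}$. With the stated probability, we therefore have $|Z-U|\le\gamma n^{6\kappa}w$ at all integer points up to time $m_*\wedge K^2$.

Together with Step 1 and Proposition 4.2(i), this forces $m_*>K^2$. It also gives the required bound at integer points. Finally, $\log Z$ and $\log U$ both oscillate by $O(\gamma n^\kappa)$ on unit cells. ∎

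## 7. Proof of Theorem 1.1

We use the comparison principle for (6.1): two solutions driven by the same noise stay ordered if they start ordered [Mu91]. By linearity, it implies that $\sup_z|\log U-\log U'|$ does not increase in time.

*Proof of Theorem 1.1.* Let $U$ solve (6.1) with $U(0)=Z(0)$. Let $U_j$ solve it from time $jK^2$, with $U_j(jK^2)=Z(jK^2)$. On the $j$-th window,
$$\sup_z|\log U-\log U_j|\le\sup_z|\log U(jK^2,z)-\log Z(jK^2,z)|.$$
So the errors in Proposition 6.1 accumulate at most additively. At most $n^{3\kappa}$ windows cover $[0,n^{2+\delta}]$. Choosing $p$ large in terms of $q$ and $\kappa$, we obtain
$$\sup_{t\le n^{2+\delta}}\sup_z|\log Z-\log U|\lesssim\gamma n^{9\kappa}$$
with probability at least $1-Cn^{-q}$.

By definition, $H_n(t,y)=\lambda^{-1}\log Z(n^2t,n(y-v_nt))$. Define $H$ by the same formula with $U$ in place of $Z$. White noise is invariant under the shear $z\mapsto z-vt$, and $n^{1/2}\sigma=\lambda\sqrt{2\chi}$. Hence $H$ solves (1.1). This proves the upper bound with $10\kappa$ in place of $\kappa$.

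For the lower bound, the first particle jump changes $H_n$ by $n^{-1/2}$ at one point, whereas $H$ is continuous. Particles jump at total rate at least one. So this happens before microscopic time $n^2$ with probability at least $1-e^{-n^2}$. ∎

*Proof of Corollary 1.2.* Split the ring into stretches of length about $n$. The invariance principle and the local limit theorem show that $\{\max|h_x|\le\sqrt n\}$ has probability at least $N^{-C}e^{-CN/n}$ under the uniform measure. So Theorem 1.1 applies.

By the comparison principle, $H$ stays within distance one of the solution started from zero. It thus suffices to prove the claim for $\lambda^{-1}\log U^{\mathbb T}(T,0)$, with $T=T_n$. Here $U^{\mathbb T}$ solves the stochastic heat equation associated with (1.1), started from $1$, on a circle of length $P=N/n\gtrsim T^2$.

Let $U^{\mathbb R}$ be the solution on the line, driven by the same noise on $[-P/2,P/2]$. Compare both solutions with the one killed at $\pm P/2$. The second moment of each difference is an exponential moment of the intersection local time of two Brownian motions, restricted to the event that both exit the interval. By Cauchy–Schwarz,
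$$\mathbb E|U^{\mathbb T}(T,0)-U^{\mathbb R}(T,0)|^2\le Ce^{CT-cP^2/T}\le Ce^{-c'T^3}.$$

For $\partial_tU=\frac12\partial_y^2U+U\xi$ on $\mathbb R$ with $U(0)=1$, the variable $2t^{-1/3}(\log U(t,0)+t/24)$ converges in law to the GOE Tracy–Widom distribution [QS23, Vir20]. By scaling, $U^{\mathbb R}(T,0)$ has the law of this solution at time $t=2\lambda^4\chi^2T$.

In particular $U^{\mathbb R}(T,0)\ge e^{-CT}$ with probability tending to one. Hence $\log U^{\mathbb T}(T,0)-\log U^{\mathbb R}(T,0)\to0$ in probability, and the claim follows. ∎

## Appendix A. The Poisson Equation for Potentials

Since $S$ preserves degree, we fix a degree $m\ge2$ and put $d=m-1$. Potentials of this degree are functions of $x_1<\dots<x_m$ modulo translation, and $S$ is a graph Laplacian on this set. Let $B_k$ be the subset with $x_m-x_1\le k$. Thus $|B_k|\asymp k^d$ for $k\ge m$.

**Lemma A.1.** *There are constants $C$, $k_0$ and a power of two $D$ with the following property. If $k\ge k_0$ and $F$ is supported in $B_k$ with zero mass, then there is $g$ supported in $B_{Dk-1}$ such that*
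$$\|g\|_*\le Ck^2\|F\|_*,\qquad\|Sg+F\|_*\le D^{-3.95}\|F\|_*.$$

*Proof.* By separation of convex sets in $\ell^2(B_{Dk})$, it suffices to show that every $u$ satisfies
$$\inf_c\|u-c\|_{\ell^2(B_k)}\le Ck^2\|Su\|_{\ell^2(B_{Dk-1})}+D^{-3.95}\|u\|_{\ell^2(B_{Dk})}. \tag{A.1}$$

Fix a large $D$, and suppose that (A.1) fails for all choices of $C$ and $k_0$. Then there are $k\to\infty$ and functions $u_k$ with
$$\|u_k\|_{\ell^2(B_{Dk})}=k^{d/2},\qquad k^2\|Su_k\|_{\ell^2(B_{Dk-1})}=o(k^{d/2}),\qquad\inf_c\|u_k-c\|_{\ell^2(B_k)}\ge D^{-3.95}k^{d/2}.$$
Test $Su_k$ against $u_k$ times a squared Lipschitz cutoff in $x_m-x_1$. This shows that the Dirichlet energy of $u_k$ on $B_{3Dk/4}$ is $O(k^{d-2})$.

The gaps $x_{i+1}-x_i$ identify the graph with the lattice points of an orthant. A single gap can be increased by one using at most $m$ moves. So this energy controls the standard lattice energy, and the discrete Rellich theorem applies. After rescaling space by $k$, a subsequence converges in $L^2$ to a function $u\in H^1$ on
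$$\{x_1<\dots<x_m,\ x_m-x_1<D/2\}$$
modulo translation.

Moves are blocked only in a boundary layer of vanishing volume. Therefore $\int\sum_i\partial_iu\,\partial_i\varphi=0$ for all smooth translation invariant $\varphi$ that vanish near $x_m-x_1=D/2$. These test functions need not vanish on the walls. Hence the symmetric extension of $u$ is harmonic on $\{\max x_i-\min x_i<D/2\}$, with $L^2$ norm bounded independently of $D$.

Consider its Taylor expansion at the origin. The only symmetric translation invariant linear function is zero. The only such quadratic forms are multiples of $\sum_{i<j}(x_i-x_j)^2$, which is not harmonic. So the terms of degree one and two vanish. Interior estimates for third derivatives give
$$\|u-u(0)\|_{L^2(x_m-x_1\le1)}\le C_mD^{-3-d/2}.$$
For $d\ge2$ and large $D$, this contradicts the lower bound $D^{-3.95}$. For $d=1$, the function $u$ is even and affine, hence constant, which is again a contradiction. ∎

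*Proof of Lemma 2.2.* The linear part of $F$ has norm $|M_1(F)|\lesssim\ell^{-s}$, and we leave it in the remainder. Now fix a degree $m\ge2$. After relabelling scales, we may assume that $F_k$ is supported in $B_k$ and that $k\ge\max(k_0,m)$.

Let $a_k=\sum_{k'\le k}M_m(F_{k'})$. Then $|a_k|\lesssim k^{d/2-s}$. If $d/2>s$, this follows by summing $|M_m(F_{k'})|\lesssim k'^{\,d/2-s}$ over $k'\le k$. If $d/2<s$, subtract the sum over $k'>k$ from $M_m(F)$.

Let $e_k=\mathbf 1_{B_k}/|B_k|$, and replace $F_k$ by $F_k+a_{k/2}e_{k/2}-a_ke_k$. The new pieces have zero mass and norm $O(k^{-s})$. Their sum, up to a top scale of order $\ell$, differs from $F$ by $O(\ell^{-s})$.

Apply Lemma A.1 to each piece. The remainder has zero mass and is supported in $B_{Dk}$, so we may iterate until the scale is of order $\ell$. The remainders that reach a given scale $k'$ have total norm at most
$$C\sum_{k\le k'}(k/k')^{3.95}k^{-s}\lesssim k'^{-s}.$$
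Let $g_{k'}$ be the sum of the corrections made at that scale. Both bounds of the lemma follow. ∎

## Appendix B. Some Gaussian Couplings

For sequences $X$ and $Y$, write $\|X-Y\|_\Sigma=\max_m|\sum_{j\le m}(X_j-Y_j)|$. For a sequence $w$ and an interval $I$, write $w(I)=\sum_{j\in I}w_j$.

We use Sakhanenko's theorem [Sa85]. *If $p>2$ and the $X_j$ are independent and centred, they can be coupled with independent $Y_j\sim\mathcal N(0,\mathbb EX_j^2)$ so that*
$$\mathbb E\|X-Y\|_\Sigma^p\le C_p\sum_j\mathbb E|X_j|^p.$$
Couplings can be glued, and optimal ones can be chosen measurably in a parameter [Vil09, Chapter 1 and Corollary 5.22]. We may therefore apply such results conditionally and in succession.

**Lemma B.1.** *Let $u,w$ be non-negative sequences of length at most $N$, with $|\sqrt{u(I)}-\sqrt{w(I)}|\le\Delta$ for all intervals $I$. Then sequences $X$ and $Y$ of independent centred Gaussians, with variances $u$ and $w$, can be coupled so that $\|X-Y\|_\Sigma$ is $O(\Delta\log^3N)$ in every $L^p$.*

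*Proof.* Bisect the index set repeatedly. For a split $I=I'\cup I''$, choose $\theta_I\in[0,\pi/2]$ with $w(I')=w(I)\cos^2\theta_I$. Start from a standard Gaussian at the root. With fresh standard Gaussians $\zeta_I$, set
$$g_{I'}=g_I\cos\theta_I+\zeta_I\sin\theta_I,\qquad g_{I''}=g_I\sin\theta_I-\zeta_I\cos\theta_I .$$
This defines a sequence $Y$ with the right law and with $Y(I)=\sqrt{w(I)}\,g_I$. Define $X$ from $u$ in the same way, using the same root variable and the same $\zeta_I$.

The two angles at $I$ differ by $O(\Delta/\sqrt{w(I)})$. Summing over the ancestors of $I$, the two versions of $g_I$ differ by $O(\Delta\log N/\sqrt{w(I)})$ in $L^2$. Hence $\|X(I)-Y(I)\|_{L^2}\lesssim\Delta\log N$ for every interval in the tree. Each partial sum is a Gaussian variable made of $O(\log N)$ such terms, and the claim follows. ∎

**Lemma B.2.** *Let $1\le r\le N/100$, and let $(\varpi_y)_{y\in\mathbb Z_N}$ be independent. Let $X_y$ be a centred function of the $\varpi_z$ with $\operatorname{dist}(y,z)\le r$, with moments of all orders bounded uniformly in $y$. Suppose that $0\le w_y\lesssim1$ and*
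$$\big|\,\|X(I)\|_{L^2}-\sqrt{w(I)}\,\big|\le r\qquad\text{for all intervals }I.$$
*Then, for $p>2$, there are independent $Y_y\sim\mathcal N(0,w_y)$ such that $\|X-Y\|_\Sigma$ is $O(rN^{2/p})$ in $L^p$.*

*Proof.* Cut the ring into an even number of consecutive blocks $I_j$, of length between $3r$ and $9r$. Let $\mathcal O$ be generated by the odd blocks.

The variable $\mathbb E[X_y\mid\mathcal O]$ depends on a single odd block. Given $\mathcal O$, the variable $X_y-\mathbb E[X_y\mid\mathcal O]$ is centred and depends on a single even block. Let $\zeta_j$ be the sum of the terms attached in this way to block $j$. Then:

- the odd $\zeta_j$ are independent;
- the even $\zeta_j$ are independent and centred given $\mathcal O$;
- all $\zeta_j$ are uncorrelated, and are $O(r)$ in every $L^q$;
- for an interval $J$ of indices, $\zeta(J)$ differs from $X(\bigcup_{j\in J}I_j)$ by $O(r)$ terms.

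Put $\bar u_j=\mathbb E\zeta_j^2$. It follows that
$$\Big|\sqrt{\bar u(J)}-\sqrt{w\big(\textstyle\bigcup_{j\in J}I_j\big)}\Big|\lesssim r. \tag{B.1}$$

Apply Sakhanenko's theorem to the odd $\zeta_j$. Then apply it to the even ones, conditionally on $\mathcal O$ and on the Gaussians just constructed. Each error is $O(rN^{1/p})$. The even Gaussians have the random variances $u_j=\mathbb E[\zeta_j^2\mid\mathcal O]$, which we now replace by their means.

The $u_j$ are non-negative, only neighbouring ones are dependent, and they are $O(r^2)$ in every $L^q$. For any $\theta>0$, truncation gives $\mathbb Eu_j^2\lesssim r^2N^\theta\bar u_j+r^4N^{-1}$. Rosenthal's inequality then yields, for large $q$ and every interval $J$ of even indices,
$$\|u(J)-\bar u(J)\|_{L^q}\lesssim N^\theta\big(r\sqrt{\bar u(J)}+r^2\big).$$
Use $|\sqrt u-\sqrt{\bar u}|\le\min\big(|u-\bar u|/\sqrt{\bar u},\,|u-\bar u|^{1/2}\big)$ and take $q$ large. This shows that $\max_J|\sqrt{u(J)}-\sqrt{\bar u(J)}|$ is $O(rN^{2\theta})$ in $L^p$.

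With $\theta=1/(2p)$, Lemma B.1 applied conditionally replaces the even Gaussians by ones with variances $\bar u_j$. Their conditional law is now deterministic, so they are independent of the odd Gaussians.

By (B.1), one more use of Lemma B.1 changes all the variances to $w(I_j)$. Finally, sample the individual $Y_y$ given these block sums. Partial sums within blocks contribute another $O(rN^{1/p})$. ∎
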